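\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mer}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
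\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\bar}[1]{\overline{#1}}

\title{Flat subbundles and relations among exponential integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An identity $\int_\sigma e^f\omega=0$ between algebraic data over $\Qbar$ is expected to follow from change of variables and Stokes' formula. For a compact cycle $\sigma$ we prove that it does, provided it persists for the conjugates of $\sigma$ under the classical motivic Galois group. In particular, the exponential period conjecture holds unconditionally, in every dimension, for cycles spanning a motive of rank one. The main step is to show that certain flat subbundles of irregular Gauss--Manin connections come from geometry. The same method proves the function field form of the conjecture with arbitrary complex powers in the integrand.
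\end{abstract}

\maketitle

\section{Introduction}

Many transcendental functions and numbers are entries of the matrix comparing the flat and algebraic frames of a flat vector bundle. For a Gauss--Manin connection these entries are periods, and every algebraic relation among them is expected to have a geometric explanation.

Bakker and Mullane \cite{BM} showed that this comparison is definable in $\R_{\mathrm{an},\exp}$ for regular connections whose local monodromy has eigenvalues of norm one. Bakker and Tsimerman \cite{BT} use their theorem to study the relations among period functions. Definability fails for $q^\alpha$ with $\alpha\notin\R$ \cite{BM} and for every irregular connection \cite{EK}, so it is not available for integrals of the shape $\int e^fg^\alpha\omega$. Our aim is to describe the relations among such integrals by another route. For exponential integrals over compact cycles we obtain a statement about numbers, and not only about functions.

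\begin{defn}\label{def:formal}
A \emph{pair} over $\Qbar$ is a tuple $v=(X,Y,f,n,m)$, where $X$ is a variety, $Y\subset X$ is closed, $f\in\cO(X)$ and $n,m\in\Z$. Let $H(v)=H^n(X,Y;f)$ be relative de Rham cohomology for the differential $d+df$, and let $B(v)$ be the corresponding rapid decay homology with coefficients in $\Qbar$. The pairing
\[\langle\omega,\gamma\rangle=(2\pi i)^{-m}\int_\gamma e^f\omega\]
is perfect over $\C$ (see \cite{HR} and \cite[Chapter 7]{FJ}). An \emph{edge} is a map $e:H(v)\to H(w)$ of one of the following kinds.
\begin{enumerate}[label=(\alph*)]
\item (Change of variables) The pullback along a morphism of pairs compatible with $f$.
\item (Stokes) The boundary map $H^n(Y,Z;f)\to H^{n+1}(X,Y;f)$, for $Z\subset Y\subset X$ closed.
\item (Cauchy) The map $\omega\mapsto\omega\wedge dq/q$ to the cohomology of $(X,Y)\times(\G_m,1)$, which raises $n$ and $m$ by one.
\end{enumerate}
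Every edge has a transpose $e^*:B(w)\to B(v)$. A relation $\sum_j\langle\omega_j,\gamma_j\rangle=0$ is \emph{formal} if, in $\bigoplus_vH(v)\otimes B(v)$, the element $\sum_j\omega_j\otimes\gamma_j$ is a sum of terms $e\omega\otimes\gamma-\omega\otimes e^*\gamma$.
\end{defn}

The exponential period conjecture of Kontsevich--Zagier \cite[\S4.3]{KZ} and Fres\'an--Jossen \cite[\S8.2]{FJ} predicts that all relations are formal. Products of integrals are integrals by Fubini's theorem, so this covers polynomial relations too.

An ordinary homology class $\sigma\in H_n(X,Y;\Qbar)$ is a rapid decay cycle for every $f$. We write $\langle\sigma\rangle$ for the span of its conjugates under Nori's motivic Galois group, that is, for the smallest submotive of $H_n(X,Y;\Qbar)$ containing $\sigma$ \cite{HM}. This subspace does not involve $f$.

\begin{thm}\label{main}
Let $X$ be a smooth affine variety over $\Qbar$ and $Y\subset X$ a simple normal crossing divisor, possibly empty. Let $f\in\cO(X)$, $\omega\in H^n(X,Y;f)$ and $\sigma\in H_n(X,Y;\Qbar)$. If
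\[\int_{\sigma'}e^f\omega=0\qquad\text{for all }\sigma'\in\langle\sigma\rangle,\]
then the relation $\int_\sigma e^f\omega=0$ is formal.
\end{thm}

We allow $X$ to be disconnected, so sums of integrals are included. We say $\sigma$ has \emph{rank one} if $\langle\sigma\rangle$ is a line. The hypothesis is then just the relation itself.

\begin{cor}\label{cor:rankone}
Let $(X_j,Y_j,f_j,\omega_j,\sigma_j)$ be finitely many tuples of the type considered in Theorem \ref{main}, with each $\sigma_j$ of rank one. Let $\eta_j$ be untwisted de Rham classes with $\int_{\sigma_j}\eta_j\neq0$. Then every polynomial relation over $\Qbar$ among the numbers
\[\int_{\sigma_j}e^{f_j}\omega_j\bigg/\int_{\sigma_j}\eta_j\]
is formal after clearing denominators.
\end{cor}
\begin{proof}
After clearing denominators, each monomial has the same number $d$ of factors integrated over each $\sigma_j$. It is therefore an integral over $\sigma=\prod_j\sigma_j^d$. The relation is a single integral over the diagonal image of $\sigma$ in a disjoint union of copies of the product pair. The motivic Galois group acts on this cycle through a character, so the theorem applies.
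\end{proof}

Simplices, balls and compact Lie groups give cycles of rank one, because the relevant homology is a line. So do the eigencycles on Fermat curves that appear in Euler's integral for ${}_1F_1$ with rational parameters. For $n=0$ the corollary is the Lindemann--Weierstrass theorem.

We do not prove the exponential period conjecture in full. For $f=0$ it is the classical period conjecture, about which Theorem \ref{main} says nothing. For arbitrary $\sigma$, however, the theorem reduces the problem to the classical conjecture and one independence statement about Siegel's $E$-functions.

\begin{cor}\label{cor:reduction}
Assume the period conjecture for pairs with $f=0$. Assume also that values at $1$ of $E$-functions which are linearly independent over $\Qbar$ stay independent over the ring of classical periods. Then every relation $\int_\sigma e^f\omega=0$, with $X,Y,f,\omega,\sigma$ as in Theorem \ref{main}, is formal.
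\end{cor}
\begin{proof}
By Lemma \ref{efunction} below, the cohomology class of the closed form $e^f\omega$ is $\sum_jc_ja_j$, where $a_j\in H^n(X,Y;0)$ and the $c_j$ are $\Qbar$-linearly independent values of $E$-functions. The second assumption gives $\int_\sigma a_j=0$ for all $j$. By the first, these relations are formal, so they also hold for the conjugates of $\sigma$. Now apply the theorem.
\end{proof}

For functions no hypothesis on the cycle is needed, and we may also allow the powers $g^\alpha$. Let $K=\C(S)$, with $S$ smooth, irreducible and of positive dimension. Fix $\alpha_1,\ldots,\alpha_r\in\C$ such that $1,\alpha_1,\ldots,\alpha_r$ are linearly independent over $\Q$; arbitrary exponents reduce to this case on a finite cover. Put
\[T=\G_a\times\G_m^r,\qquad \cL=\Big(\cO_T,\ d+dt+\sum_j\alpha_j\,dq_j/q_j\Big).\]
In a pair over $K$ we replace $f$ by a morphism $\phi=(f,g_1,\ldots,g_r):X\to T_K$, and we let $H(v)$ be cohomology with coefficients in $\phi^*\cL$. It carries a Gauss--Manin connection. Choose a radius of a Zariski dense holomorphic disk in $S(\C)$, and let $\Mer$ be the field of germs of meromorphic functions along small initial open segments of this radius. Every connection over $K$ has a basis of solutions in $\Mer$. We put $B(v)=\Hom_\nabla(H(v),\Mer)$. Its elements are the functionals
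\[\omega\mapsto\int_\gamma e^fg_1^{\alpha_1}\cdots g_r^{\alpha_r}\,\omega\]
attached to flat families of cycles (see \cite{Hien}). Finally, we add one more kind of edge:
\begin{enumerate}[label=(\alph*),start=4]
\item (Constants) The map $H(v)\to H(c\times v)$, $\omega\mapsto a\times\omega$, where $c$ is a good pair (see \S\ref{sec:geom}) defined over $\C$ and $a\in H(c)$.
\end{enumerate}
This rule replaces an integral that does not depend on the point of $S$ by its value.

\begin{thm}\label{functional}
Every relation $\sum_j\langle\omega_j,\gamma_j\rangle=0$ in $\Mer$ among pairs over $K$ is formal for the edges \textup{(a)--(d)}.
\end{thm}

For ordinary periods, results of this kind are due to Ayoub \cite{Ay1,Ay2} and Nori; see \cite[\S4]{BT}. On the numerical side, Huber and W\"ustholz \cite{HW} settled the linear relations among classical $1$-periods, and Fres\'an and Jossen \cite{FJ} relate particular cases of the exponential conjecture to the Siegel--Shidlovskii theorem. The only transcendence input to Theorem \ref{main} is Beukers' refinement \cite{Beu} of that theorem, which lifts relations among numbers to relations among functions. Theorem \ref{functional} cannot finish the proof, because rule (d) takes all numerical identities for granted. The new point is to avoid this rule by means of a residue at the degenerate fiber.

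Several of our tools are borrowed. Describing motives by linear formulas in the edges follows Barbieri-Viale and Prest \cite{BVP}. Good pairs are due to Beilinson \cite{Bei} and Nori, and the comparison of two base points in Lemma \ref{fixed} goes back to Nori and Jossen. The tensor structure and duality for exponential motives are constructed in \cite{FJ}; we prove them in the form we need.

\subsection*{Notation}
Varieties are reduced and quasi-projective, but not necessarily connected. Cohomology is algebraic de Rham cohomology, computed with holonomic $\cD$-modules and their six operations \cite{Bo}, and indexed so that a flat bundle sits in degree zero. Thus $H^*(X,Y;\phi)$ is the cohomology of $j_!j^*\phi^*\cL$, where $j:X\setminus Y\to X$ is the inclusion. For $X$ smooth affine and $Y$ a simple normal crossing divisor, it is computed by the complex $\Omega^\bullet(X,Y)$ of forms vanishing on each component of $Y$. By \emph{excision} we mean the invariance of cohomology under proper maps of pairs which are isomorphisms over $X\setminus Y$.

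\section{Geometric subspaces}\label{sec:geom}

We work in two settings at once. In the \emph{numerical setting}, $k=\Qbar$, $T=\G_a$, $S=\G_m$ with coordinate $\tau$, and the edges are (a)--(c). In the \emph{functional setting}, $k=\C$, the varieties $T$ and $S$ are as in Theorem \ref{functional}, and the edges are (a)--(d). The letter $F$ stands for $k$ or for $K=k(S)$. The goal of this section is to show that the subspaces cut out by the edges are stable under the usual operations of linear algebra and under taking flat sections.

\begin{defn}
Consider finite direct sums of spaces $H(v)$, with $v$ a pair over $F$. A map between two such sums is \emph{elementary} if its matrix entries are $k$-linear combinations of edges. A subspace $N\subset M$ is \emph{geometric} if it is the projection to $M$ of the kernel of an elementary map $\Phi:M\oplus M'\to M''$. We call $\Phi$ a \emph{formula} for $N$.

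Let $\cA_F$ be the category of quotients $N/N'$ of geometric subspaces. Its morphisms, the \emph{geometric maps}, are the linear maps whose graphs have geometric preimage.
\end{defn}

By introducing auxiliary variables one sees that geometric subspaces are closed under sums, intersections, and images and preimages under elementary maps. Hence $\cA_F$ is a $k$-linear abelian category, and the forgetful functor to $F$-vector spaces is exact and faithful. In particular, the inverse of a bijective geometric map is geometric. The interest of the definition comes from the following criterion.

\begin{lemma}\label{criterion}
Let $\omega\in\bigoplus_jH(v_j)$ and $\gamma\in\bigoplus_jB(v_j)$. If $\omega$ lies in a geometric subspace annihilated by $\gamma$, then the relation $\sum_j\langle\omega_j,\gamma_j\rangle=0$ is formal.
\end{lemma}
\begin{proof}
Let $\Phi$ be a formula for the subspace, and lift $\omega$ to $(\omega,\omega')\in\ker\Phi$. The cycle $(\gamma,0)$ annihilates $\ker\Phi$. Since the pairings are perfect and $\Phi^*$ is $k$-linear, we have $(\gamma,0)=\Phi^*\gamma''$ for some cycle $\gamma''$. Modulo the defining relations,
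\[\omega\otimes\gamma=(\omega,\omega')\otimes\Phi^*\gamma''\equiv\Phi(\omega,\omega')\otimes\gamma''=0.\qedhere\]
\end{proof}

Over $K$ the edges are horizontal, so each object $Q$ of $\cA_K$ has a connection. By generic base change, any finite set of pairs and edges spreads out over a dense open $S^\circ\subset S$ on which the cohomology groups of the pairs, in all degrees, are flat bundles compatible with base change. The formulas for $Q$ then define a flat bundle $\cQ$ on $S^\circ$, and the same formulas define its fibers. In this situation we say $Q$ is \emph{defined over} $S^\circ$, and similarly for geometric maps.

In the numerical setting, replacing every $f$ by $\tau f$ turns objects and maps of $\cA_k$ into objects and maps of $\cA_K$. These are defined over all of $\G_m$, because $H^n(X,Y;\tau f)$ is the Fourier transform of a regular holonomic module on $\A^1$. Thus $Q\in\cA_k$ has a \emph{scaled bundle} $\cQ$ on $\G_m$, with fiber $Q$ at $\tau=1$. It should not be confused with the constant object $Q\otimes_kK$.

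The product of two pairs is $(X\times X',\,Y\times X'\cup X\times Y')$, with the morphisms to $T$ added using the group law and the indices $n,m$ added as well. A pair is \emph{good} if $X\setminus Y$ is smooth of pure dimension $n$ and $H^i(X,Y;\phi)=0$ for $i\neq n$.

\begin{prop}\label{structure}\hspace{1in}
\begin{enumerate}
\item\label{str1} The category $\cA_F$ has a symmetric tensor product compatible with that of $F$-vector spaces. Its unit $\one$ is the cohomology of a point.
\item\label{str2} Every object has a dual, for $F=k$ in the numerical setting and for $F=K$ in the functional setting.
\item\label{str3} In the functional setting, each composition factor of the connection on an object of $\cA_K$ is a direct summand of the connection on some $P\in\cA_K$. In the numerical setting, each composition factor of a scaled bundle is a direct summand of the scaled bundle of some $P\in\cA_k$.
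\end{enumerate}
\end{prop}

The proof rests on four lemmas. The first gives part \eqref{str1}.

\begin{lemma}\label{basic}\hspace{1in}
\begin{enumerate}
\item\label{basic1} Each $H(v)$ is geometrically isomorphic to a cohomology group of a complex whose terms come from good pairs and whose differentials are edges.
\item\label{basic2} If $w$ is good, then $H(v\times w)=H(v)\otimes H(w)$ for every $v$, and $e\otimes1$ is geometric for every edge $e$. If $v$ is also good, then so is $v\times w$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part \eqref{basic1}, Jouanolou's trick and homotopy invariance allow us to assume $X\subset\A^N$ is affine. We construct closed subvarieties $Y=X_{-1}\subset X_0\subset\cdots\subset X_d=X$ by descending induction, so that $\dim(X_i\setminus Y)\leq i$ and $(X_i,X_{i-1})$ is good in degree $i$.

Given $X_i$, choose a closed $Y'\supset Y$ with $\dim(Y'\setminus Y)<i$ such that $X_i\setminus Y'$ is affine and smooth of pure dimension $i$, or empty. The extension by zero of $\phi^*\cL[i]$ from $X_i\setminus Y'$ is a holonomic module on $\A^N$. Let $\cF$ be its direct image on $\PP^N$, and let $u$ be the inclusion of the complement of a general hyperplane. The hyperplane is non-characteristic for $\cF$, so $u_!u^*\cF$ is again the direct image of its restriction to $\A^N$. Its cohomology is therefore the cohomology of a holonomic module on one affine space, and also the compactly supported cohomology of a holonomic module on another. Hence it is concentrated in degree zero. (This is the argument of \cite[Lemma 3.3]{Bei}.) Let $X_{i-1}$ be the union of $Y'$ with the hyperplane section of $X_i$.

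The groups $H^i(X_i,X_{i-1};\phi)$ form a complex computing $H^*(X,Y;\phi)$. The identification is geometric, since it is induced by the pullbacks
\[H^n(X,Y;\phi)\hookrightarrow H^n(X_n,Y;\phi)\twoheadleftarrow H^n(X_n,X_{n-1};\phi).\]

In part \eqref{basic2}, the assertions about cohomology are the K\"unneth formula. If $e$ is of type (a), (c) or (d), then $e\otimes1$ is an edge of the same type, up to sign and a permutation of factors. If $e$ is the boundary map of $Z\subset Y\subset X$ and $w=(X',Y')$, then up to sign and excision $e\otimes 1$ is the boundary map of the triple
\[(Z\times X'\cup X\times Y')\subset(Y\times X'\cup X\times Y')\subset X\times X'.\qedhere\]
\end{proof}

Consequently every object of $\cA_F$ is isomorphic to a subquotient of a sum of good pairs. Tensoring a formula with a good pair shows that tensor products of such subquotients, and of geometric maps between them, are geometric. The symmetry is a pullback up to sign. This proves Proposition \ref{structure}\eqref{str1}.

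The next two lemmas concern flat sections. Let $C$ be a smooth, affine, geometrically connected curve over $F$, let $Z\subset C(F)$ be finite and nonempty, and let $h:C\to S^\circ$ be a morphism over $k$. For a flat bundle $\cQ$ on $S^\circ$ put
\[\Psi(\cQ)=H^1(C,Z;h^*\cQ).\]
The other relative cohomology groups vanish, so $\Psi$ is exact. There is an exact sequence
\begin{equation}\label{seq}
0\to H^0(C,h^*\cQ)\to\bigoplus_{z\in Z}(h^*\cQ)_z\xrightarrow{\ \partial\ }\Psi(\cQ)\to H^1(C,h^*\cQ)\to0 .
\end{equation}

\begin{lemma}\label{transport}
The functor $\Psi$ takes objects and maps of $\cA_K$ defined over $S^\circ$ to objects and maps of $\cA_F$, and the map $\partial$ in \eqref{seq} is geometric. For $W\in\cA_k$, regarded as a constant object, we have $\Psi(W\otimes\cQ)=W\otimes\Psi(\cQ)$ geometrically.
\end{lemma}
\begin{proof}
Suppose the pair $v$ spreads out to $(\cX,\cY)$ over $S^\circ$. By the Leray spectral sequence and base change, $\Psi$ takes $H(v)$ to the cohomology of the pair
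\[\Psi v=(\cX_C,\ \cY_C\cup\cX_Z,\ \phi,\ n+1,\ m)\]
over $F$. As in Lemma \ref{basic}\eqref{basic2}, it takes edges to edges, up to sign and excision. Being exact, it then takes the subspace defined by a formula to a geometric subspace.

For $H(v)$, the map $\partial$ is, up to excision, the boundary map of $\cY_C\subset\cY_C\cup\cX_Z\subset\cX_C$. For subquotients it is the induced map. The last assertion follows from $\Psi(c\times v)=c\times\Psi v$ for a good pair $c$ over $k$.
\end{proof}

\begin{lemma}\label{fixed}
Let $Q\in\cA_K$ be defined over $S^\circ$, let $s\in S^\circ(k)$, and let $W\subset\cQ_s$ be the space of values of global flat sections. In the numerical setting, assume $\cQ$ is a scaled bundle and $s=1$. Then:
\begin{enumerate}
\item\label{fixed1} $W$ is geometric over $k$.
\item\label{fixed2} The map $W\otimes_kK\to Q$ sending a value to its flat section is geometric over $K$.
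\end{enumerate}
\end{lemma}
\begin{proof}
In the numerical setting, $W$ is the kernel of $\partial$ for $F=k$, $C=\G_m$ and $Z=\{1\}$. In the functional setting every subspace of an object of $\cA_k$ is geometric, since the edges (d) out of a point reach every vector in the cohomology of a good pair. This proves part \eqref{fixed1}.

For part \eqref{fixed2}, the point $s$ and the generic point of $S$ are two distinct $K$-points of $S^\circ_K$. By Bertini's theorem they lie on a smooth, affine, geometrically connected curve $C\subset S^\circ_K$. Let $Z$ consist of these two points. The kernel of $\partial$ is a geometric subspace of $(\cQ_s\otimes K)\oplus Q$. It contains the graph of our map, and it injects into the first summand because a flat section on $C$ is determined by one value. So the graph is the intersection of $\ker\partial$ with $(W\otimes K)\oplus Q$.
\end{proof}

The last lemma uses Mochizuki's theorem \cite[\S1.4 and Chapter 19]{Mo}: the direct images of a semisimple holonomic $\cD$-module under a morphism of smooth complex projective varieties are semisimple.

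\begin{lemma}\label{clean}
Let $Z$ be smooth over $F$ and let $\phi:Z\to T_F$ be proper. Then $H^*_c(Z;\phi)\to H^*(Z;\phi)$ is an isomorphism. If $F=K$, these groups are semisimple connections.
\end{lemma}
\begin{proof}
Choose a normal crossing compactification $j:Z\to\bar Z$ on which the coordinates of $\phi$ are morphisms to $\PP^1$. If $F=K$, spread it out over a small open subset of $S$. Take \'etale coordinates at a boundary point in which the boundary is $x_1\cdots x_l=0$, and in which $f$ is either regular (we then put $a=0$) or a monomial $x^{-a}$. The connection form is
\[df+\sum_{i\leq l}\beta_i\,dx_i/x_i+(\text{regular}).\]
Since $\phi$ is proper, along each $x_i=0$ either $f$ has a pole or some $g_j$ has nonzero order. By the assumption on the $\alpha_j$, for each $i$ we therefore have $a_i>0$ or $\beta_i\notin\Z$.

Let $\mathbf e$ be the generator of $\phi^*\cL$, and let $\mu\in\Z^l$. If $a_i>0$, then $x_i\partial_i(x^\mu\mathbf e)$ is a unit times $x^{\mu-a}\mathbf e$. If $a_i=0$, then $\partial_i(x^\mu\mathbf e)$ is a unit times $x^\mu\mathbf e/x_i$. So each $x^\mu\mathbf e$ generates $j_*\phi^*\cL$ near the point, and $j_*\phi^*\cL$ is the minimal extension. The same is true for $\cL^{-1}$, whence $j_!\phi^*\cL=j_*\phi^*\cL$ by duality. This gives the first claim.

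For the second, apply Mochizuki's theorem to the minimal extension of $\phi^*\cL$ to a smooth projective model of the total space, and restrict to the generic point of $S$. Semisimplicity over $\C$ implies semisimplicity over $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
It remains to prove parts \eqref{str2} and \eqref{str3}. Let $v$ be a good pair and put $U=X\setminus Y$. By resolution of singularities and excision we may assume
\[(X,Y)=(\bar X\setminus D,\ E\setminus D),\]
where $\bar X$ is smooth and proper over $T_F$, and $D,E$ are divisors without common components whose union has simple normal crossings. Let $\cF$ be the direct image on $\bar X$ of the extension by zero of $\phi^*\cL$ from $U$ to $X$. The localization and Gysin triangles build $\cF$ from shifts of the restrictions of $\phi^*\cL$ to the closed strata $Z$ of $(\bar X,D\cup E)$.

For $F=K$, the composition factors of $H(v)$ thus occur in the groups $H^i(Z;\phi)$, which are semisimple by Lemma \ref{clean}. In the numerical setting we take the strata over $k$ and apply the lemma to $\tau f$. With Lemma \ref{basic}\eqref{basic1}, this proves part \eqref{str3}.

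The same triangles show that $H^*_c(\bar X,\cF)\to H^*(\bar X,\cF)$ is an isomorphism. Put
\[v'=(\bar X\setminus E,\ D\setminus E,\ -\phi,\ n,\ n-m),\]
and let $\cF'$ be the analogous complex for $v'$. As $D\cup E$ has normal crossings, $\cF'[2n]$ is the Verdier dual of $\cF$. Hence $v'$ is good, and $H(v')$ is dual to $H(v)$, compatibly with the connections. Let $c\in H(v)\otimes H(v')$ be the identity tensor.

\medskip\noindent\emph{Claim. The map $c:\one\to H(v)\otimes H(v')$ is geometric.}\medskip

In the functional setting $c$ is a flat section, so this follows from Lemma \ref{fixed}. In the numerical setting we may assume $U$ is connected. Write $v\times v'=(V,V_0)$, with function $\psi=f(x)-f(y)$. The diagonal $\Delta\cong U$ is closed in $V$ and disjoint from $V_0$, and $\psi$ vanishes on it. Since $\cF\boxtimes\cF'$ is a direct image from $V$, we have
\[\End(\cF)=H^{2n}_{\mathrm{diag}}(\bar X\times\bar X,\cF\boxtimes\cF')=H^{2n}_\Delta(V;\psi)=H^0(U)=k.\]
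The image of the identity of $\cF$ in $H^{2n}(V,V_0;\psi)=\Hom(H^n_c(\cF),H^n(\cF))$ is the natural map, which is $c$.

To realize this with edges, choose a section $s$ of a vector bundle on $V$ with zero set $\Delta$. Let $V'$ be the total space of the dual bundle, and let $R=\{\xi\in V':\xi(s)=1\}$. Then $R$ is an affine space bundle over $V\setminus\Delta$, so $L=H^{2n}(V',R;\psi)$ is the line $H^{2n}_\Delta(V;\psi)$. Its map to $H^{2n}(V,V_0;\psi)$ is geometric, being given by the pullbacks
\[H^{2n}(V',R;\psi)\to H^{2n}(V',R|_{V_0};\psi)\xleftarrow{\ \sim\ }H^{2n}(V,V_0;\psi).\]
It remains to see that $L$, with twist $m=n$, is geometrically isomorphic to $\one$. By purity, each of the following changes is made by pullbacks that are isomorphisms on $L$.
\begin{itemize}
\item Restrict to a neighborhood $O$ of $(u,u)$ in a slice $U\times\{u\}$, small enough that there is an \'etale map $x:O\to\A^n$ with $x^{-1}(0)=\{(u,u)\}$.
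\item Replace $\psi$ by $0$, using the function $\lambda\psi$ on $O\times\A^1$ and the fibers $\lambda=1,0$.
\item Replace $s$ by $x$, by comparing both with the section $(s,x)$ of the direct sum.
\item Replace $O$ by $\A^n$, along $x$.
\end{itemize}
So $L$ depends only on $n$. Now take $v=(\G_m,1)^n$ and $f=0$. Then $v'\cong(\A^1,\{0,1\})^n$, and $L\to H(v)\otimes H(v')$ is an isomorphism of lines. The target is isomorphic to $\one$ by edges of types (b) and (c). This proves the claim.

Let $d=\dim H(v)$, which we may assume positive. Consider the geometric map
\[\theta:H(v)\otimes H(v')\to H(v)^{\otimes d}\otimes H(v')^{\otimes d}\]
which tensors with $c^{\otimes(d-1)}$ and then antisymmetrizes in both groups of factors. A computation in dual bases gives $\theta(p\otimes p')=\frac1d\langle p,p'\rangle\,\theta(c)$, with $\theta(c)\neq0$. Hence the evaluation pairing, which equals $d\cdot(\theta\circ c)^{-1}\circ\theta$, is geometric too. So good pairs have duals.

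The transpose of a geometric map between objects with duals is geometric, and the kernel and cokernel of the map are dual to the cokernel and kernel of its transpose. By Lemma \ref{basic}\eqref{basic1} every $H(v)$ has a dual, and then so does every object defined by formulas. This proves part \eqref{str2}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{functional}}

In both proofs we show that a certain flat subbundle is geometric and then apply Lemma \ref{criterion}. We begin with the functional setting, where this is true of all flat subbundles.

\begin{prop}\label{allflat}
In the functional setting, every subspace $N$ of an object $Q\in\cA_K$ which is stable under the connection is geometric.
\end{prop}
\begin{proof}
After dividing by the largest geometric subspace of $N$, we may assume $N$ contains no nonzero geometric subspace. Suppose $N\neq0$, and choose a simple subconnection $\Sigma\subset N$. By Proposition \ref{structure}\eqref{str3}, $\Sigma$ is a direct summand of the connection on some $P\in\cA_K$. The composition $P\to\Sigma\subset Q$ is a flat section of $P^\vee\otimes Q$, so it gives a geometric map $\one\to P^\vee\otimes Q$ by Lemma \ref{fixed}. Contracting with $P$ shows that $P\to Q$ is geometric. Its image $\Sigma$ is then geometric, a contradiction.
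\end{proof}

\begin{proof}[Proof of Theorem \ref{functional}]
The cycles $\gamma_j$ define a horizontal map $\bigoplus_jH(v_j)\to\Mer$. Its kernel contains $(\omega_j)$ and is geometric by Proposition \ref{allflat}. Apply Lemma \ref{criterion}.
\end{proof}

From now on we are in the numerical setting, with the data of Theorem \ref{main}. Put
\[H=H^n(X,Y;0),\qquad M=H^n(X,Y;f).\]
The scaled bundle of $M$ is the free $k[\tau^{\pm1}]$-module
\[\cM=H^n\big(\Omega^\bullet(X,Y)[\tau^{\pm1}],\ d+\tau\,df\big),\]
with connection $\partial_\tau+f$. If $\omega(\tau)$ is a cocycle, then the coefficients of the Laurent series $e^{\tau f}\omega(\tau)$ are closed forms. Taking their classes defines a horizontal map
\[\eps:\cM\to H((\tau)).\]
The series $\eps(\omega)$ converges for $\tau\neq0$, and its integral over an ordinary cycle $\sigma'$ is $\int_{\sigma'}e^{\tau f}\omega(\tau)$.

Recall that $\sum c_j\tau^j/j!$ is an $E$-function precisely when $\sum c_jx^j$ is a $G$-function. We use two published results.
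\begin{itemize}
\item A series in $\Qbar[[x]]$ annihilated by a Picard--Fuchs operator over $\Qbar(x)$ is a $G$-function \cite[Chapter II and Appendix to Chapter V]{An}.
\item Let $F_1,\ldots,F_d$ be $E$-functions satisfying a first order linear system over $\Qbar(\tau)$ with no pole at $\tau=1$. Then every $\Qbar$-linear relation among the $F_j(1)$ is the specialization of a $\Qbar[\tau]$-linear relation among the $F_j$ \cite[Theorem 1.3]{Beu}.
\end{itemize}

\begin{lemma}\label{efunction}
For every section $\omega$ of $\cM$, the coordinates of $\tau^N\eps(\omega)$ are $E$-functions for $N\gg0$.
\end{lemma}
\begin{proof}
We may assume $\omega(\tau)=\sum_{a\geq0}\omega_a\tau^a$ is a polynomial in $\tau$. Write $e^{\tau f}\omega(\tau)=\sum_jc_j\tau^j/j!$. Then
\[\sum_jc_jx^j=\sum_a\frac{a!\,x^a\,\omega_a}{(1-xf)^{a+1}}.\]
This is a closed form on the complement of $\{xf=1\}$ in $X_{k(x)}$, and it vanishes on the components of $Y$. For small $x$, its integrals over the cycles in $H_n(X,Y)$ are periods of this family of pairs. They are therefore annihilated by a Picard--Fuchs operator. The coordinates of $\sum_j[c_j]x^j\in H[[x]]$ are complex linear combinations of these integrals and have algebraic coefficients, so they are $G$-functions.
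\end{proof}

The next lemma takes the place of rule (d). Let $C\subset\G_m$ be a dense open subset, let $Z$ be one point of $C(k)$, and form $\Psi$ for the inclusion of $C$. Define
\[\rho:\Psi(\cM)\to H^1(C,\cM)\to H,\qquad\omega(\tau)\,d\tau\mapsto\Res_{\tau=0}\eps(\omega)\,d\tau.\]

\begin{lemma}\label{residue}
There is a good pair whose cohomology $\ell$ is a line, such that $\rho$ is geometric as a map $\Psi(\cM)\to H\otimes\ell$.
\end{lemma}
\begin{proof}
Put $C^+=C\cup\{0\}$ and $b=(C^+\times\A^1,\{\tau\xi=1\})$, where $\xi$ is the coordinate on $\A^1$. The hyperbola $\{\tau\xi=1\}$ is isomorphic to $C$, so $b$ has the cohomology of $C^+$ with supports at $0$. Thus $b$ is good in degree $2$, and $\ell=H^2(b)$ is a line.

Let $w_\lambda$ be the pair $(X,Y)\times b$ with function $\lambda\tau f$, in degree $n+2$. Here $\lambda$ is $0$, or $1$, or the coordinate on an additional factor $\A^1$. For $\lambda=0,1$, its cohomology is computed by
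\[\Omega^\bullet(X,Y)\otimes\big(\Omega^\bullet(C)/\Omega^\bullet(C^+)\big)[-1]\]
with the differential $d+d(\lambda\tau f)$. For variable $\lambda$ we tensor further with $\Omega^\bullet(\A^1)$. In all three cases $\tau$ acts locally nilpotently. Multiplication by $e^{\lambda\tau f}$ is therefore defined, and it identifies the complex with the untwisted one. It follows that the restrictions from variable $\lambda$ to $\lambda=1$ and $\lambda=0$ are isomorphisms. They give a geometric isomorphism $H(w_1)\cong H(w_0)=H\otimes\ell$, induced by multiplication by $e^{\tau f}$.

Now consider the geometric composition
\[\Psi(\cM)\to H^{n+1}(X\times C,Y\times C;\tau f)\to H(w_1)\cong H\otimes\ell,\]
in which the first map is a pullback and the second is a boundary map, up to excision. It sends $\omega(\tau)\,d\tau$ to the class of the polar part of $e^{\tau f}\omega(\tau)\,d\tau$. Identifying $\ell$ with $k$ by the residue, this is $\pm\rho$.
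\end{proof}

\begin{prop}\label{kernel}
Let $A\subset H$ be geometric. Let $\cN$ be the kernel of the map $\bar\eps:\cM\to(H/A)((\tau))$ induced by $\eps$. Then the fiber $N\subset M$ of $\cN$ at $\tau=1$ is geometric.
\end{prop}
\begin{proof}
Note that $\cN$ is a flat subbundle, and that inclusions between flat subbundles can be checked on one fiber. Let $N_0$ be the largest geometric subspace of $N$, and put $Q=M/N_0$. The scaled bundle $\cN_0$ lies in $\cN$, so $\bar\eps$ factors through $\cQ$.

Suppose $N\neq N_0$. By Proposition \ref{structure}\eqref{str3}, applied to a simple subbundle of $\cN/\cN_0$, there is an object $P\in\cA_k$ with
\[W_0:=\Hom_\nabla(\cP,\cN/\cN_0)\neq0.\]
We will show that $W_0$ is a geometric subspace of $P^\vee\otimes Q$. The image of the contraction $W_0\otimes P\to Q$ is then a nonzero geometric subspace of $N/N_0$, contrary to the choice of $N_0$.

By Lemma \ref{fixed}\eqref{fixed1}, the larger space $W=\Hom_\nabla(\cP,\cQ)\subset P^\vee\otimes Q$ is geometric. By Lemma \ref{fixed}\eqref{fixed2} and contraction, the evaluation map
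\[W\otimes\cP\to\cQ\]
is geometric over $K$, where $W$ is regarded as a constant object. Choose a dense open $C\subset\G_m$ over which this map is defined. By Lemma \ref{residue}, the map $\rho$ induces a geometric map $\Psi(\cQ)\to(H/A)\otimes\ell$. Together with Lemma \ref{transport}, we obtain geometric maps over $k$
\[W\otimes\Psi(\cP)\to\Psi(\cQ)\to(H/A)\otimes\ell.\]
Since $\Psi(\cP)$ has a dual, the adjoint map
\[W\to\Psi(\cP)^\vee\otimes(H/A)\otimes\ell\]
is geometric as well.

The map $\Psi(\cP)\to H^1(C,\cP)$ is surjective. So $w\in W$ lies in the kernel of the adjoint map if and only if $\Res_{\tau=0}\bar\eps(w(p))\,d\tau=0$ for every section $p$ of $\cP$ on $C$. Replacing $p$ by $\tau^jp$ for all $j\in\Z$, we see that this means $\bar\eps\circ w=0$. The kernel is thus $W_0$, which is therefore geometric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first check that the annihilator of $\langle\sigma\rangle$ in $H\otimes\C$ is $A\otimes\C$ for a geometric subspace $A\subset H$. By the construction of Nori motives \cite{HM}, $\langle\sigma\rangle$ is the orbit of $\sigma$ under the algebra of endomorphisms of $v\mapsto B(v)$ on a sufficiently large finite diagram of pairs with $f=0$. Such an endomorphism is determined by the images of a set of basis vectors, subject to $k$-linear equations in the transposed edges. So $\langle\sigma\rangle$ is the projection of $\ker\Phi^*$ for some elementary map $\Phi:M''\to H\oplus M'$. We may then take
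\[A=\{a\in H:(a,0)\in\operatorname{im}\Phi\}.\]

Let $\cN$ and $N$ be as in Proposition \ref{kernel}. We claim $\omega\in N$. Choose a basis $b_1,\ldots,b_d$ of $\cM$ and write $\omega=\sum_jc_jb_j(1)$ with $c_j\in k$. By Lemma \ref{efunction} we may rescale the basis by a power of $\tau$ so that the coordinates of each $\eps(b_j)$ are $E$-functions. The hypothesis of the theorem says that
\[\sum_jc_j\,\bar\eps(b_j)(1)=0.\]
Let $\lambda$ be a linear form on $H/A$. The $E$-functions $\lambda\bar\eps(b_j)$ satisfy a first order system with coefficients in $k[\tau^{\pm1}]$. By Beukers' theorem, the relation among their values lifts to a relation over $k[\tau]$. In other words, $\omega$ lies in the fiber at $1$ of the flat subbundle $\ker(\lambda\bar\eps)$. The intersection of these subbundles, as $\lambda$ runs through a basis, is $\cN$. Intersections of flat subbundles commute with taking fibers, so $\omega\in N$.

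Finally, $\sigma$ annihilates $N$, because $\eps(\cN)\subset A((\tau))$ and $\sigma$ annihilates $A$. The subspace $N$ is geometric by Proposition \ref{kernel}, so Lemma \ref{criterion} shows that the relation is formal.
\end{proof}

For ordinary periods, Bakker and Tsimerman \cite{BT} prove more than a statement over $K$: the expected transcendence degree is attained along every Zariski dense analytic germ in $S$. We end with an example showing that Theorem \ref{functional} has no such extension without further hypotheses.

\begin{eg}
Let $S=\A^1\times\G_m$, with coordinates $(z,w)$. The function $e^z$ is a period of a point with $f=z$, and $\log w$ is a period of the pair $(\G_m,\{1,w\})$. They are algebraically independent over $K=\C(z,w)$, and the differential Galois group of the two connections is $\G_m\times\G_a$. Along a Zariski dense analytic curve one would thus expect $z$, $w$, $e^z$ and $\log w$ to generate a field of transcendence degree at least $3$. On the curve $w=e^z$ they generate $\C(z,e^z)$, which has transcendence degree $2$.
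\end{eg}

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{Ay1} J. Ayoub, Une version relative de la conjecture des p\'eriodes de Kontsevich--Zagier, \emph{Ann. of Math.} 181 (2015), 905--992.

\bibitem{Ay2} J. Ayoub, La version relative de la conjecture des p\'eriodes de Kontsevich--Zagier revisit\'ee, \emph{Tohoku Math. J.} 71 (2019), 465--485.

\bibitem{BM} B. Bakker and S. Mullane, Definable structures on flat bundles, \emph{Bull. Lond. Math. Soc.} 55 (2023).

\bibitem{BT} B. Bakker and J. Tsimerman, Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture, arXiv:2208.05182.

\bibitem{BVP} L. Barbieri-Viale and M. Prest, Definable categories and $\mathbb{T}$-motives, \emph{Rend. Semin. Mat. Univ. Padova} 139 (2018).

\bibitem{Bei} A. Beilinson, On the derived category of perverse sheaves, in \emph{$K$-theory, arithmetic and geometry}, Lecture Notes in Math. 1289, Springer, 1987, 27--41.

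\bibitem{Beu} F. Beukers, A refined version of the Siegel--Shidlovskii theorem, \emph{Ann. of Math.} 163 (2006), 369--379.

\bibitem{Bo} A. Borel et al., \emph{Algebraic $D$-modules}, Academic Press, 1987.

\bibitem{EK} H. Esnault and M. Kerz, Algebraic flat connections and o-minimality, arXiv:2506.07498.

\bibitem{FJ} J. Fres\'an and P. Jossen, \emph{Exponential motives}, book manuscript.

\bibitem{Hien} M. Hien, Periods for flat algebraic connections, \emph{Invent. Math.} 178 (2009), 1--22.

\bibitem{HR} M. Hien and C. Roucairol, Integral representations for solutions of exponential Gauss--Manin systems, \emph{Bull. Soc. Math. France} 136 (2008), 505--532.

\bibitem{HM} A. Huber and S. M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.

\bibitem{HW} A. Huber and G. W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge University Press, 2022.

\bibitem{KZ} M. Kontsevich and D. Zagier, Periods, in \emph{Mathematics unlimited---2001 and beyond}, Springer, 2001, 771--808.

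\bibitem{Mo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340, 2011.

\end{thebibliography}

\end{document}
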